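# Commuting varieties are not Du Bois, and the range of Chevalley restriction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the variety of pairs of commuting complex $n\times n$ matrices does not have rational singularities when $n\ge 900$. It is not even Du Bois. In every positive characteristic it fails to be $F$-injective when $n\ge1200$. This disproves conjectures of Stark and Kadyrsizova. We also show that the Chen–Ngô conjecture on invariants of commuting $d$-tuples fails for every simple Lie algebra outside types $A$ and $C$. For all classical Lie algebras and for $G_2$, we determine exactly the values of $d$ for which it holds.

## 1. Introduction

Let $G$ be a connected reductive group with Lie algebra $\mathfrak g$, Cartan subalgebra $\mathfrak t$ and Weyl group $W$. The *commuting scheme* $\mathfrak C^d_{\mathfrak g}\subset\mathfrak g^d$ is defined by the equations $[X_i,X_j]=0$. Write $\mathfrak C^d_n$ when $\mathfrak g=\mathfrak{gl}_n$, and let $C_n$ be the reduced scheme of $\mathfrak C^2_n$. The ground field is $\mathbb C$ unless stated otherwise.

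Gan and Ginzburg [GG] recalled the old question whether $\mathfrak C^2_n$ is reduced, and proved that its ring of invariants is reduced. Two general problems lie behind this. How mild are the singularities of $\mathfrak C^2_{\mathfrak g}$? Is the invariant ring of $\mathfrak C^d_{\mathfrak g}$ always that of $\mathfrak t^d$?

### 1.1. Singularities

The variety $C_n$ is irreducible of dimension $n^2+n$ in every characteristic [MT]. Ginzburg [Gi] proved that its normalization is Cohen–Macaulay over $\mathbb C$. The strongest known result is the recent theorem of Sempliner and Yang [SY]: $\mathfrak C^2_{\mathfrak g}$ is normal and Cohen–Macaulay in characteristic zero and in large characteristic ($p>n$ for $\mathfrak{gl}_n$). This settles the Artin–Hochster conjecture in those characteristics.

The stronger form of that conjecture asks for rational singularities. Stark [St, Conjecture 3.1] stated it in terms of Quot schemes of points on surfaces. Kadyrsizova [Ka, Conjecture 2] conjectured that $C_n$ is $F$-regular in positive characteristic. Both statements are known for $n=2$. We show that even much weaker properties fail.

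**Theorem A.**

1. *Over $\mathbb C$, the variety $C_n$ is not Du Bois for $n\ge900$. In particular, it does not have rational singularities.*
2. *Over any algebraically closed field of positive characteristic, $C_n$ is not $F$-injective for $n\ge1200$. In particular, it is not Frobenius split, $F$-rational or $F$-regular.*

**Corollary B.** *The variety of commuting pairs in a complex simple Lie algebra of rank at least $900$ is not Du Bois. For $n\ge900$, the scheme $\operatorname{Quot}^n_{\mathbb P^2}(\mathcal O^{\oplus n})$ does not have rational singularities.*

The proof rests on a general inequality, Theorem 2.1. On a Du Bois or $F$-injective cone, a low-degree element of the canonical module bounds the dimension of the total tangent space. For $C_n$ the permitted excess dimension is $O(n^{3/2})$, while commuting triples produce an excess of order $n^2$. The proof does not use [Gi] or [SY].

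### 1.2. Invariants

Chen and Ngô [CN1], in their work on the Hitchin map in higher dimensions, conjectured that the restriction map
$$\operatorname{res}:\mathcal O(\mathfrak C^d_{\mathfrak g})^G\longrightarrow\mathcal O(\mathfrak t^d)^W$$
is always an isomorphism. Its kernel is the nilradical, because every closed orbit of commuting tuples meets $\mathfrak t^d$ [Ri].

The conjecture is known for all $d$ in type $A$ (Vaccarino [Va], Domokos [Do]) and in type $C$ [CN2]. It is known for $d\le2$ in all types, by Joseph [Jo] and Li–Nadler–Yun [LNY].

**Theorem C.** *For simple $\mathfrak g$, the map $\operatorname{res}$ is an isomorphism for all $d$ if and only if $\mathfrak g$ has type $A$ or $C$. In the other types the following holds.*

| Type | $\operatorname{res}$ is an isomorphism | $\mathcal O(\mathfrak C^d_{\mathfrak g})^G$ is not reduced |
|---|---|---|
| $B_n$ $(n\ge3)$, $D_n$ $(n\ge7)$ | $d\le3$ | $d\ge4$ |
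| $D_4,D_5,D_6$ | $d\le4$ | $d\ge5$ |
| $G_2$ | $d\le2$ | $d\ge3$ |
| $F_4,E_8$ | $d\le2$ | $d\ge4$ |
| $E_6,E_7$ | $d\le2$ | $d\ge5$ |

For example, $\det(\operatorname{tr}X_iX_j)_{1\le i,j\le4}$ is a nonzero nilpotent function on $\mathfrak C^4_{\mathfrak{so}_7}$.

Theorem C contradicts the main characteristic-zero theorem of Song, Xia and Xu [SXX], which asserts the conjecture for all orthogonal groups and all $d$. Remark 4.5 identifies the statement there that fails. We verify the $\mathfrak{so}_7$ example in two independent ways, and we prove the positive orthogonal cases without relying on [SXX].

Chang [Ch] found that a *super* analogue of the conjecture fails for $\mathfrak{so}_7$. See [KLM, LLC] for related work in physics. Our $G_2$ case is a formal consequence of the known structure of the Cachazo–Douglas–Seiberg–Witten ring (Section 5). The other cases do not depend on that result.

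Theorem C leaves six pairs undecided: $d=3$ for $F_4,E_6,E_7,E_8$, and $d=4$ for $E_6,E_7$. We do not claim that the thresholds in Theorem A are optimal.

## 2. An obstruction to being Du Bois or $F$-injective

In Sections 2 and 3, the field $k$ is either $\mathbb C$ or algebraically closed of characteristic $p>0$.

A reduced complex scheme $X$ is *Du Bois* if $\mathcal O_X\to\underline\Omega^0_X$ is a quasi-isomorphism. Rational singularities are Du Bois [Ko]. In characteristic $p$, the scheme $X$ is *$F$-injective* if Frobenius acts injectively on the local cohomology of its local rings.

For an affine scheme $Z$, let $TZ$ be the space of pairs consisting of a point of $Z$ and a Zariski tangent vector at that point.

**Theorem 2.1.** *Let $S=k[z_1,\dots,z_N]$. Let $P\subset S$ be a homogeneous radical ideal whose minimal primes all have height $c\ge1$. Let $J=(f_1,\dots,f_c)\subset P$ be generated by a homogeneous regular sequence. Put $X=\operatorname{Spec}S/P$ and $Z=\operatorname{Spec}S/J$. Suppose $\psi\notin J$ is homogeneous and $\psi P\subset J$.*

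*If $X$ is Du Bois or $F$-injective, then*
$$\dim TZ\le 2\dim X+2\deg\psi .$$

The case $P=J$, $\psi=1$ belongs to the circle of jet-scheme criteria for complete intersections initiated by Mustață [Mu]. The point here is that $X$ need not be a complete intersection.

*Proof.* Put $\delta=\dim TZ-2\dim X$.

**Step 1: a valuation.** Stratify $Z$ by the rank of the Jacobian matrix of $(f_1,\dots,f_c)$. There is a smooth irreducible locally closed subvariety $\Sigma\subset Z$ on which this rank is a constant $\rho$, and such that
$$\dim TZ=\dim\Sigma+N-\rho .$$
Fix $w\in\Sigma$ and put $s=N-\dim\Sigma$. Renumber so that $df_1,\dots,df_\rho$ are independent at $w$. Choose local parameters $t_1,\dots,t_N$ at $w$ such that $t_i=f_i$ for $i\le\rho$ and the ideal of $\Sigma$ is $(t_1,\dots,t_s)$.

Give $t_i$ weight $2$ for $i\le\rho$, weight $1$ for $\rho<i\le s$, and weight $0$ for $i>s$. For $g\in k[[t_1,\dots,t_N]]$, let $v(g)$ be the least weight of a monomial occurring in $g$. The sum of the weights of the variables is
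$$\kappa=\rho+s=2N-\dim TZ=2c-\delta. \tag{1}$$

Near $w$, write $f_j=\sum_{i\le s}g_it_i$. Along $\Sigma$, the differential $df_j$ lies in the span of $dt_1,\dots,dt_\rho$. So $g_i$ vanishes on $\Sigma$ for $\rho<i\le s$, and hence
$$v(f_j)\ge2\quad\text{for all }j. \tag{2}$$
A nonzero polynomial $g\in S$ vanishes at $w$ to order at most $\deg g$. Therefore
$$v(g)\le2\deg g. \tag{3}$$

**Step 2: a reduction.** It suffices to find, for each $\eta>0$, a homogeneous ideal $\mathfrak J$ with
$$(J:P)\subset J+\mathfrak J,\qquad v(g)\ge\delta-\eta\ \text{ for all }g\in\mathfrak J. \tag{4}$$
Indeed, $\psi$ is then congruent modulo $J$ to a homogeneous $\psi'\in\mathfrak J$ of the same degree. Since $\psi\notin J$, we have $\psi'\neq0$. By (3), $2\deg\psi\ge v(\psi')\ge\delta-\eta$.

We use the standard identification of the map $\operatorname{Ext}^c_S(S/P,S)\to\operatorname{Ext}^c_S(S/J,S)$ with the inclusion
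$$\omega_X=(J:P)/J\ \subset\ S/J=\omega_Z .$$

**Step 3: characteristic $p$.** Let $q=p^e$ and $f=f_1\cdots f_c$. Let $\Phi$ generate $\operatorname{Hom}_S(F^e_*S,S)$ as an $F^e_*S$-module. The dual of the $e$-th Frobenius of $Z$ is the map $u\mapsto\Phi(f^{q-1}u)$ on $S/J$. By functoriality it restricts on $\omega_X$ to the dual of the $e$-th Frobenius of $X$.

If $X$ is $F$-injective, local duality shows that this restriction maps onto $\omega_X$. So the homogeneous ideal $\mathfrak J=\Phi(f^{q-1}S)$ satisfies $(J:P)\subset J+\mathfrak J$.

In $k[[t_1,\dots,t_N]]$, write
$$f^{q-1}=\sum_{0\le m_i<q}g_m^{\,q}\,t^m .$$
The map $\Phi$ extends to the completion and satisfies $\Phi(g^qh)=g\Phi(h)$. Thus $\mathfrak J$ lies in the ideal generated by the $g_m$. Different summands have no monomials in common, so (2) gives
$$q\,v(g_m)+(q-1)\kappa\ \ge\ v(g_m^qt^m)\ \ge\ v(f^{q-1})\ \ge\ 2c(q-1).$$
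By (1), $v(g_m)\ge(1-1/q)\delta$. Taking $q$ large proves (4).

**Step 4: characteristic zero.** Let $\sigma:Y\to\mathbb A^N$ be a log resolution of $J$ that is an isomorphism outside $Z$. Write $J\mathcal O_Y=\mathcal O_Y(-F)$ and $E=F_{\rm red}$.

Schwede [Sch] proved that $R\sigma_*\mathcal O_E\simeq\underline\Omega^0_{Z_{\rm red}}$, compatibly with the natural maps from the structure sheaf. If $X$ is Du Bois, functoriality of $\underline\Omega^0$ shows that $\mathcal O_Z\to\mathcal O_X$ factors through $R\sigma_*\mathcal O_E$. Hence $\omega_X$ lies in the image of
$$\operatorname{Ext}^c_S(R\sigma_*\mathcal O_E,S)\longrightarrow S/J. \tag{5}$$

To compute this image, let $K$ be the Koszul complex of $f_1,\dots,f_c$. The $f_i$ define a surjection $\mathcal O_Y(F)^c\to\mathcal O_Y$, whose Koszul complex is exact. Twist that complex by $\mathcal O_Y(-E)$ and replace its last term by $\mathcal O_Y$. This gives a locally free resolution $K'$ of $\mathcal O_E$ with
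$$K'_0=\mathcal O_Y,\qquad K'_i=\mathcal O_Y(iF-E)^{\binom ci}\quad(1\le i\le c).$$
The inclusions $\mathcal O_Y\subset\mathcal O_Y(iF-E)$ define a map of complexes $\sigma^*K\to K'$. It is adjoint to $\mathcal O_Z\to R\sigma_*\mathcal O_E$.

By Grothendieck duality, (5) is the map on $H^c$ induced by
$$R\sigma_*\mathcal Hom(K',\omega_{Y/\mathbb A^N})\longrightarrow\operatorname{Hom}_S(K,S).$$
For small $\varepsilon>0$ we have $iF-E=\lfloor(i-\varepsilon)F\rfloor$. Local vanishing [La, §9.4] says that $\omega_{Y/\mathbb A^N}(-\lfloor\lambda F\rfloor)$ has no higher direct images for $\lambda\ge0$. Its direct image is the multiplier ideal $\mathcal J(J^\lambda)$.

We may therefore push forward term by term. The displayed map becomes the inclusion of a subcomplex whose last term is $\mathfrak J=\mathcal J(J^{c-\varepsilon})$. So the image of (5) is $(J+\mathfrak J)/J$.

The ideal $\mathfrak J$ is homogeneous because $J$ is. The valuation $v$ comes from a weighted blow-up along $\Sigma$ and has log discrepancy $\kappa$. Hence every $g\in\mathfrak J$ satisfies
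$$v(g)>(c-\varepsilon)v(J)-\kappa\ge\delta-2\varepsilon .$$
This proves (4). ∎

## 3. Proof of Theorem A

### 3.1. Many tangent vectors

Large families of commuting triples go back to Guralnick [Gu]. Sethuraman and Šivic [SS] showed that the jet schemes of $\mathfrak C^2_n$ are reducible for large $n$. We need a quantitative statement.

**Lemma 3.1.** *For $n\ge30$,*
$$\dim T\mathfrak C^2_n=n^2+\dim\mathfrak C^3_n\ \ge\ 2n^2+\frac{n^2}{15}-4 .$$

*Proof.* The tangent space at $(X,Y)$ is the kernel of $(A,B)\mapsto[A,Y]+[X,B]$. Under the trace form, the image of this map is the orthogonal complement of the common centralizer $\mathfrak z(X,Y)$. So the tangent space has dimension $n^2+\dim\mathfrak z(X,Y)$. Since $\mathfrak z(X,Y)$ is the fibre of $\mathfrak C^3_n\to\mathfrak C^2_n$, the equality follows.

Let $a$ be the integer nearest to $4n/15$, and put $b=n-2a$. Then $a\le b\le2a$. Consider flags $V_1\subset V_2\subset V=k^n$ with successive quotients of dimensions $a,b,a$. They form a variety of dimension $m=2ab+a^2$. For each flag, the operators mapping $V\to V_2\to V_1\to0$ form a vector space of dimension $m$.

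The commutator of two such operators lies in $\operatorname{Hom}(V/V_2,V_1)$. So flags equipped with three commuting operators of this kind are cut out by $3a^2$ local equations in a smooth variety of dimension $4m$. Every component of this locus has dimension at least
$$4m-3a^2=8an-15a^2=\frac{16}{15}n^2-15\Big(a-\frac{4n}{15}\Big)^2\ge\frac{16}{15}n^2-4 .$$

Regard $V$ as a module over $k[x,y,z]$, and let $\mathfrak m=(x,y,z)$. On the open subset where $\mathfrak mV=V_2$ and $\mathfrak m^2V=V_1$, the triple determines the flag. This subset is nonempty: take the direct sum of $2a-b$ copies of $k[x]/(x^3)$ and $b-a$ copies of $k[x,y]/(x^2,y^2)$. The bound on $\dim\mathfrak C^3_n$ follows. ∎

### 3.2. A canonical element of low degree

Let $S=k[\mathfrak{gl}_n^2]$. Let $I$ be the ideal of entries of $[X,Y]$, and let $P=\sqrt I$. Then $P$ is prime of height $c=n^2-n$.

**Lemma 3.2.** *There are an ideal $J\subset I$ generated by a regular sequence of $c$ quadrics, and a homogeneous $\psi\notin P$, such that $\psi P\subset J$ and*
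$$\deg\psi\le0.95\,n^{3/2}\quad(\operatorname{char}k=0),\qquad \deg\psi\le1.1\,n^{3/2}\quad(\operatorname{char}k>0).$$

*Proof.* Expanding $\operatorname{tr}[X,X^aY^{b+1}]=0$ gives the following identity in $S$:
$$\operatorname{tr}\big(M\,[X,Y]\big)=0,\qquad M=\sum_{i=0}^bY^{b-i}X^aY^i. \tag{6}$$
On commuting pairs, $M=(b+1)X^aY^b$. Exchanging the roles of $X$ and $Y$ gives another solution $M$, which equals $(a+1)X^aY^b$ on commuting pairs.

Call the monomial $x^ay^b$ *good* if $a+1$ or $b+1$ is nonzero in $k$. Let $m_1,\dots,m_n$ be the first $n$ good monomials, ordered by degree. After rescaling, we have homogeneous matrices $M_1,\dots,M_n$ with $\operatorname{tr}(M_j[X,Y])=0$, such that $M_j=m_j(X,Y)$ on commuting pairs.

Choose an $n$-dimensional subspace $L\subset\mathfrak{gl}_n$ with basis $L_1,\dots,L_n$. Let $J$ be generated by the $c$ coordinates of $[X,Y]$ in $\mathfrak{gl}_n/L$. Put
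$$\psi=\det\big(\operatorname{tr}(M_jL_i)\big)_{1\le i,j\le n}.$$

For general $L$, the generators of $J$ are $c$ general linear combinations of the generators of $I$. They form a regular sequence, since $I$ has height $c$.

If $L$ is the space of diagonal matrices with its standard basis, then $\psi$ restricts on diagonal pairs to $\det(m_j(x_i,y_i))$. This polynomial is nonzero. Hence $\psi\notin P$ for general $L$. Fix $L$ with both properties.

Modulo $J$ we can write $[X,Y]=\sum_i\mu_iL_i$, and the $\mu_i$ generate $I/J$. By (6),
$$\sum_i\operatorname{tr}(M_jL_i)\,\mu_i=0\quad\text{in }S/J,\qquad j=1,\dots,n.$$
Cramer's rule gives $\psi I\subset J$.

At a commuting pair where $X$ has distinct eigenvalues, the tangent space of $\mathfrak C^2_n$ has dimension $n^2+n$. So the scheme is smooth there, and $IS_P=PS_P$. It follows that $IS_Q=PS_Q$ for every prime $Q$ of height $c$. All associated primes of $J$ have height $c$, so $\psi P\subset J$.

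It remains to bound $\deg\psi=\sum_i\deg m_i$. There are $j(j+1)/2\ge j^2/2$ monomials of degree less than $j$. In characteristic zero all are good, so $\deg m_i\le\sqrt{2(i-1)}$. Thus
$$\deg\psi\le\int_0^n\sqrt{2x}\,dx<0.95\,n^{3/2}.$$

In characteristic $p$, the number of monomials of degree less than $j$ that are not good is $\binom{\lfloor(j+1)/p\rfloor}{2}\le j^2/8$. So at least $3j^2/8$ are good, and
$$\deg\psi\le\int_0^n\sqrt{8x/3}\,dx<1.1\,n^{3/2}.\qquad∎$$

### 3.3. Conclusion

Suppose $n\ge30$ and $C_n$ is Du Bois or $F$-injective. The scheme $Z=\operatorname{Spec}S/J$ contains $\mathfrak C^2_n$, so $\dim TZ\ge\dim T\mathfrak C^2_n$. Theorem 2.1 and Lemma 3.1 give
$$2n^2+\frac{n^2}{15}-4\le2(n^2+n)+2\deg\psi .$$
By Lemma 3.2,
$$\frac1{15}\le\frac4{n^2}+\frac2n+\frac{\beta}{\sqrt n},$$
where $\beta=1.9$ in characteristic zero and $\beta=2.2$ otherwise.

The right side decreases with $n$. It is less than $0.066<1/15$ for $(n,\beta)=(900,1.9)$ and for $(n,\beta)=(1200,2.2)$. This proves Theorem A. ∎

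**Remark 3.3.** For $n\ge32$, Lemma 3.1 gives $\dim T\mathfrak C^2_n>2(n^2+n)$. Taking $\psi=1$ in Theorem 2.1 has two further consequences in this range.

* The almost-commuting scheme $\{[X,Y]+ij=0\}$ of [GG] is not Du Bois. It is a reduced complete intersection of dimension $n^2+2n$, and its tangent space at $(X,Y,0,0)$ is $T_{(X,Y)}\mathfrak C^2_n\oplus\mathbb C^{2n}$.
* The scheme of pairs with diagonal commutator is not $F$-pure. It is a reduced complete intersection of dimension $n^2+n$ containing $\mathfrak C^2_n$ [Kn, Yo]. This disproves [Ka, Conjecture 3].

## 4. Invariants for orthogonal Lie algebras

From now on $k=\mathbb C$. In this section $\mathfrak g=\mathfrak{so}_N$ consists of skew-symmetric matrices, with $N=2n$ or $2n+1$. Put $R=\mathcal O(\mathfrak C^d_{\mathfrak g})^{O_N}$.

### 4.1. Reduction to one degree

Let $U$ be the span of variables $x_1,\dots,x_d$. Let $\mathcal E$ be the space of even polynomials in these variables with zero constant term. We evaluate polynomials on the universal commuting tuple $X=(X_1,\dots,X_d)$. Even polynomials give symmetric matrices and odd polynomials give skew-symmetric ones.

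Let $\mathcal T=\operatorname{Sym}(\mathcal E)$, graded by degree in the $x_i$. Write $p(e)$ for the generator corresponding to $e\in\mathcal E$. By the first fundamental theorem for $O_N$ [We], the homomorphism
$$\operatorname{ev}:\mathcal T\to R,\qquad p(e)\mapsto\tfrac12\operatorname{tr}e(X),$$
is surjective. It is $GL(U)$-equivariant.

As in [SXX], we use the square root of a determinant as a generating function. Define $E_j(e)\in\mathcal T$ by
$$\sum_{j\ge0}E_j(e)u^j=\exp\Big(\sum_{i\ge1}\frac{(-1)^{i-1}}{i}\,p(e^i)u^i\Big).$$
Then $\sum_j\operatorname{ev}E_j(e)\,u^j=\det(1+ue(X))^{1/2}$.

Let $E_j(e_1,\dots,e_j)$ be the symmetric multilinear form with $E_j(e,\dots,e)=E_j(e)$. It equals $p(e_1)\cdots p(e_j)/j!$ plus products of fewer generators. Hence $E_j$ embeds $\operatorname{Sym}^j\mathcal E$ in $\mathcal T$, and $\mathcal T$ is the direct sum of the images $\mathcal T^{(j)}$.

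**Lemma 4.1.** *The map $\operatorname{res}$ for $SO_N$ is surjective. It is injective if and only if*
$$\operatorname{ev}E_{n+1}(q)=0\quad\text{for every quadratic form }q\in\operatorname{Sym}^2U. \tag{7}$$

*Proof.* First consider $R$. On $\mathfrak t^d$, the joint eigenvalues of $X$ are $\pm t_1,\dots,\pm t_n\in\mathbb C^d$, together with $0$ if $N$ is odd. So $E_j(e)$ restricts to the $j$-th elementary symmetric function of $e(t_1),\dots,e(t_n)$.

Thus $\mathcal T^{(j)}$ restricts to zero for $j>n$. For $j\le n$ and monomials $e_i$, the elements $E_j(e_1,\dots,e_j)$ restrict, up to nonzero scalars, to the orbit-sum basis of $\mathcal O(\mathfrak t^d)^{W(B_n)}$. So $R\to\mathcal O(\mathfrak t^d)^{W(B_n)}$ is surjective, and it is injective exactly when $\operatorname{ev}\mathcal T^{(j)}=0$ for all $j>n$. In particular, (7) is necessary.

Assume (7). If $f_1,\dots,f_d$ are odd polynomials, the $f_i(X)$ are commuting skew-symmetric matrices. Substituting them in (7) gives $\operatorname{ev}E_{n+1}(\sum f_i^2)=0$.

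Now let $e\in\mathcal E$ have nondegenerate quadratic part $\sum\ell_i^2$. We claim that $e$ agrees with some $\sum f_i^2$ up to any prescribed degree. Start with $f_i=\ell_i$. The lowest homogeneous part of $e-\sum f_i^2$ can be written as $2\sum\ell_ig_i$ with $g_i$ homogeneous of odd degree at least $3$. Replacing $f_i$ by $f_i+g_i$ removes it and changes only higher terms. This proves the claim.

Since $R$ is graded, it follows that $\operatorname{ev}E_{n+1}(e)=0$. By density this holds for all $e\in\mathcal E$. Multiplicativity of the generating function, applied to $(1+ue)(1+\varepsilon e')$, gives
$$p(e')E_j(e)=(j+1)E_{j+1}(e',e,\dots,e)+jE_j(e'e,e,\dots,e).$$
By induction, $\operatorname{ev}\mathcal T^{(j)}=0$ for all $j>n$.

For odd $N$, the groups $O_N$ and $SO_N$ have the same invariants, and we are done.

For $N=2n$, the $SO_N$-invariants are $R\oplus R^-$, where $O_N$ acts on $R^-$ by the determinant. By the first fundamental theorem for $SO_N$, the $R$-module $R^-$ is generated by polarized Pfaffians $\operatorname{Pf}(f_1(X),\dots,f_n(X))$ with $f_i$ odd.

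Apply $\operatorname{Pf}(AfA^t)=\det A\cdot\operatorname{Pf}f$ with $A=1+\varepsilon e(X)/2$. This gives
$$\tfrac12\operatorname{tr}(e)\operatorname{Pf}(f)=n\operatorname{Pf}(ef,f,\dots,f).$$
So the polarized Pfaffians of odd monomials span $R^-$ over $\mathbb C$. They restrict to nonzero multiples of $\sum_{w\in S_n}\prod_if_i(t_{w(i)})$. These sums form a basis of the part of $\mathcal O(\mathfrak t^d)^{W(D_n)}$ that is odd in each $t_i$. Hence $R^-$ always maps isomorphically onto that part. ∎

### 4.2. When the condition holds

**Proposition 4.2.** *Condition (7) holds if $d\le3$. It also holds if $d=4$, $N=2n$ and $n\le6$.*

*Proof.* Let $f,g,h\in U$ and $e\in\operatorname{Sym}^2U$, all evaluated at $X$. The $2N\times2N$ matrix
$$\begin{pmatrix}uf&1+ue+uh\\-1-ue+uh&ug\end{pmatrix}$$
is skew-symmetric. Its blocks commute, so its determinant is
$$\det\big(1+2ue+u^2(e^2+q)\big),\qquad q=fg-h^2 .$$
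Its Pfaffian has degree at most $N$ in $u$ and constant term $\pm1$. A power series with constant term $1$ has a unique square root with constant term $1$. Therefore
$$\sum_j\operatorname{ev}E_j\big(2ue+u^2(e^2+q)\big)\quad\text{has degree at most $N$ in $u$.} \tag{8}$$

The forms $q=fg-h^2$ are exactly those of rank at most $3$. Set $e=0$ in (8) and take the coefficient of $u^{2n+2}$. This gives $\operatorname{ev}E_{n+1}(q)=0$ for all such $q$, which settles $d\le3$.

Suppose $N=2n$. The part of the coefficient of $u^{2n+1}$ that is linear in $e$ gives
$$\operatorname{ev}E_{n+1}(e,q,\dots,q)=0 .$$
So the polynomial map $q\mapsto\operatorname{ev}E_{n+1}(q)$ and its first derivatives vanish on forms of rank at most $3$.

For $d=4$, these forms make up the irreducible hypersurface $\det q=0$. Each coordinate of the map is therefore divisible by $(\det q)^2$, which has degree $8$. The map has degree $n+1$, so it is zero when $n\le6$. ∎

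### 4.3. When the condition fails

Write $\mathbb S_\lambda U$ for the irreducible $GL(U)$-module with highest weight $\lambda$.

**Lemma 4.3.** *Suppose $\mathbb S_\lambda U$ occurs in the degree $2n+2$ part of $\ker(\operatorname{ev})$. If $N=2n+1$, then $\lambda_4=0$. If $N=2n$, then $\lambda_4\le2$ and $\lambda_5=0$.*

*Proof.* Put $m=2n+2$. Consider formal complete contractions of $m$ skew-symmetric two-index tensors, each labelled by an element of $U$. Equivalently, these are formal products of traces of noncommutative words. By the first fundamental theorem they span $\mathcal O(\mathfrak g^d)^{O_N}$ in degree $m$.

By the second fundamental theorem [We], all linear relations among them are spanned by the following *determinantal relations*. Choose two disjoint sets $\mathsf A,\mathsf B$, each consisting of $N+1$ of the $2m$ indices. Pair the remaining indices in a fixed way. Then take the alternating sum over all pairings of $\mathsf A$ with $\mathsf B$.

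By complete reducibility and the first fundamental theorem, the invariants in the commutator ideal are spanned by products of traces in which one word contains a commutator. Dividing the formal contractions by these expressions gives the degree $m$ part of $\mathcal T$. Hence $\ker(\operatorname{ev})$ in degree $m$ is spanned by the images of the determinantal relations.

Let $N=2n+1$. Then $\mathsf A\cup\mathsf B$ contains all the indices. Each tensor has type $\mathsf{AA}$, $\mathsf{BB}$ or $\mathsf{AB}$. Up to an overall sign, we may assume that each tensor of the last type has its first index in $\mathsf A$.

Exchanging the labels of two tensors of the same type performs two transpositions among the rows and columns of the determinant. So it leaves the relation unchanged. The relations of a given shape therefore span a quotient of
$$\operatorname{Sym}^aU\otimes\operatorname{Sym}^bU\otimes\operatorname{Sym}^cU .$$
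By Pieri's rule, every constituent has at most three rows.

Let $N=2n$. Exactly two indices lie outside $\mathsf A\cup\mathsf B$. If they belong to the same tensor, the relation is zero by skew-symmetry. Otherwise their contraction multiplies two matrices, with labels $x,y\in U$. The image of the relation in $\mathcal T$ depends on these labels only through $xy\in\operatorname{Sym}^2U$.

The other tensors fall into three types as before. So the relations of a given shape span a quotient of
$$\operatorname{Sym}^aU\otimes\operatorname{Sym}^bU\otimes\operatorname{Sym}^cU\otimes\operatorname{Sym}^2U .$$
Pieri's rule gives $\lambda_4\le2$ and $\lambda_5=0$. ∎

**Proposition 4.4.** *Condition (7) fails in each of the following cases:*

1. $N=2n+1$, $n\ge3$, $d\ge4$;
2. $N=2n$, $n\ge4$, $d\ge5$;
3. $N=2n$, $n\ge7$, $d\ge4$.

*Proof.* The elements $E_{n+1}(q)$ span a submodule of $\mathcal T$, in degree $2n+2$, isomorphic to
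$$\operatorname{Sym}^{n+1}(\operatorname{Sym}^2U)=\bigoplus_\mu\mathbb S_{2\mu}U .$$
Here $\mu$ runs over the partitions of $n+1$ with at most $d$ parts. In the three cases take, respectively,
$$\mu=(n-2,1,1,1),\qquad(n-3,1,1,1,1),\qquad(n-5,2,2,2).$$
By Lemma 4.3, the summand $\mathbb S_{2\mu}U$ does not lie in $\ker(\operatorname{ev})$. ∎

Lemma 4.1 and Propositions 4.2 and 4.4 prove the first two rows of Theorem C.

**Remark 4.5.** For $N=7$ and $d=4$, the nonzero element $\det(p(x_ix_j))\in\mathcal T$ spans a copy of $\mathbb S_{(2,2,2,2)}U$. Lemma 4.3 alone therefore shows that $\det(\operatorname{tr}X_iX_j)\ne0$ in $R$. This function vanishes on $\mathfrak t^4$ because $\dim\mathfrak t=3$.

The key lemma of [SXX, §3], a degree bound for the square root of the determinant, asserts that $\operatorname{ev}E_j=0$ for all $j>n$. It is false in the cases of Proposition 4.4.

## 5. The remaining types

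### 5.1. Levi subalgebras

**Lemma 5.1.** *Let $\mathfrak l=\operatorname{Lie}L$ be a Levi subalgebra of $\mathfrak g$, and put $\mathfrak l'=[\mathfrak l,\mathfrak l]$. If $\mathfrak C^d_{\mathfrak g}/\!/G$ is reduced, so is $\mathfrak C^d_{\mathfrak l'}/\!/L$. If $(\mathfrak C^d_{\mathfrak g})_{\rm red}$ is Du Bois, so is $(\mathfrak C^d_{\mathfrak l'})_{\rm red}$.*

*Proof.* Choose a semisimple element $s$ with centralizer $L$. Luna's slice theorem [Lu] gives a saturated affine open neighbourhood $\mathfrak l^\circ\subset\mathfrak l$ of $s$ such that $\mathfrak l^\circ/\!/L\to\mathfrak g/\!/G$ is étale and
$$G\times^L\mathfrak l^\circ\simeq\mathfrak g\times_{\mathfrak g/\!/G}\mathfrak l^\circ/\!/L .$$
We may assume that $\operatorname{ad}x$ is invertible on $\mathfrak g/\mathfrak l$ for all $x\in\mathfrak l^\circ$. Then, over any $\mathbb C$-algebra, the conditions $X_1\in\mathfrak l^\circ$ and $[X_1,X_i]=0$ force $X_i\in\mathfrak l$.

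Let $\mathfrak C^\circ\subset\mathfrak C^d_{\mathfrak l}$ be the open subscheme where $X_1\in\mathfrak l^\circ$. Base change along $X_1:\mathfrak C^d_{\mathfrak g}\to\mathfrak g$ gives
$$G\times^L\mathfrak C^\circ\simeq\mathfrak C^d_{\mathfrak g}\times_{\mathfrak g/\!/G}\mathfrak l^\circ/\!/L .$$
So both $G\times^L\mathfrak C^\circ\to\mathfrak C^d_{\mathfrak g}$ and $\mathfrak C^\circ/\!/L\to\mathfrak C^d_{\mathfrak g}/\!/G$ are étale.

Now $\mathfrak C^d_{\mathfrak l}=\mathfrak z(\mathfrak l)^d\times\mathfrak C^d_{\mathfrak l'}$, and the point $(s,0,\dots,0)\in\mathfrak C^\circ$ lies over the vertex of the cone $\mathfrak C^d_{\mathfrak l'}$. Being reduced and being Du Bois are local in the smooth topology. So the relevant property holds near the vertex, and by scaling it holds everywhere. ∎

The algebra $F_4$ has a Levi subalgebra of type $B_3$. The algebra $E_8$ has one of type $D_7$. Both $E_6$ and $E_7$ have one of type $D_4$. Together with Section 4 and the known case $d\le2$, this proves the last two rows of Theorem C.

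*Proof of Corollary B.* A simple Lie algebra of rank at least $900$ has a Levi subalgebra with $\mathfrak l'=\mathfrak{sl}_{900}$. Also $C_{900}$ is the product of $\mathbb A^2$ with the commuting variety of $\mathfrak{sl}_{900}$. The first claim follows from Theorem A and Lemma 5.1.

For the second, consider the length $n$ quotients $\mathcal O^{\oplus n}\to Q$ that are supported in $\mathbb A^2$ and for which $\mathbb C^n\to H^0(Q)$ is bijective. They form an open subscheme of the Quot scheme. It parametrizes $\mathbb C[x,y]$-module structures on $\mathbb C^n$, so it is isomorphic to $\mathfrak C^2_n$. Apply Theorem A. ∎

### 5.2. Gram determinants and $G_2$

Let $\mathfrak g$ be simple, with Killing form $(\ ,\ )$ and dual Coxeter number $h^\vee$. Let $\xi,\eta$ be generic odd elements of $\mathfrak g$, so that their coordinates generate the exterior algebra $\bigwedge(\mathfrak g^*\oplus\mathfrak g^*)$. Let $\mathcal A$ be the quotient of this algebra by the coordinates of $[\xi,\xi]$, $[\xi,\eta]$ and $[\eta,\eta]$. Put $s=(\xi,\eta)\in\mathcal A$. It is known that
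$$s^d\ne0\iff d<h^\vee. \tag{9}$$
This is part of the conjecture of Cachazo, Douglas, Seiberg and Witten. It was proved for classical types in [CDSW, Wi, Et], for $G_2$ by Etingof and Kac [EK], and for all exceptional types by Cederwall and Ferretti [CF].

**Proposition 5.2.** *The function $\Gamma_d=\det\big((X_i,X_j)\big)_{1\le i,j\le d}$ is nonzero on $\mathfrak C^d_{\mathfrak g}$ if and only if $d<h^\vee$.*

*Proof.* Let $M$ be the part of $\mathcal O(\mathfrak C^{2d}_{\mathfrak g})$ that is multilinear in the $2d$ arguments $X_1,\dots,X_d,Y_1,\dots,Y_d$. It is the quotient of $(\mathfrak g^*)^{\otimes2d}$ by the span of the multilinear forms that factor through the bracket of two arguments.

Comparing presentations, the bidegree $(d,d)$ part of $\mathcal A$ is the largest quotient of $M$ on which $S_d\times S_d$ acts by the product of the two sign characters. The element $\det((X_i,Y_j))\in M$ transforms by this character and maps to $\pm d!\,s^d$. So it is zero exactly when $s^d=0$.

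The $d\times d$ minors of a generic symmetric $2d\times2d$ matrix span an irreducible $GL_{2d}$-module, of highest weight $(2^d)$. The commutator ideal is $GL_{2d}$-stable. Hence $\det((X_i,Y_j))$ vanishes on $\mathfrak C^{2d}_{\mathfrak g}$ if and only if the principal minor $\Gamma_d$ does.

Finally, $\mathfrak C^d_{\mathfrak g}$ is a retract of $\mathfrak C^{2d}_{\mathfrak g}$, so $\Gamma_d$ vanishes on one exactly when it vanishes on the other. Now apply (9). ∎

The function $\Gamma_d$ vanishes on $\mathfrak t^d$ when $d>\operatorname{rank}\mathfrak g$. It is therefore a nonzero nilpotent invariant whenever
$$\operatorname{rank}\mathfrak g<d<h^\vee .$$
This range is nonempty exactly outside types $A$ and $C$. For $\mathfrak{so}_7$ it consists of $d=4$, which confirms Remark 4.5 independently.

For $G_2$ the range consists of $d=3$. Since $\mathfrak C^3_{\mathfrak g}$ is an equivariant retract of $\mathfrak C^d_{\mathfrak g}$ for $d\ge3$, this proves the remaining row and completes Theorem C. ∎
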